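\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\def\Ric{\mathrm{Ric}}
\def\Vol{\mathrm{Vol}}
\def\tr{\operatorname{tr}}
\def\diam{\operatorname{diam}}
\def\supp{\operatorname{supp}}
\def\R{\mathbb{R}}
\def\cH{\mathcal{H}}
\def\e{\varepsilon}

\begin{document}

\title[Limits under an intermediate Ricci lower bound]{Non-collapsed limits under an intermediate Ricci curvature lower bound}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
In this work, we prove that in every dimension $n\geq 5$, a non-collapsed limit of manifolds with a lower bound on $\Ric_2$ is a topological manifold. Here $\Ric_2$ is the sum of two sectional curvatures with a common direction. A compact limit is homeomorphic to the approximating manifolds. These conclusions were known under a lower bound on the sectional curvature, by Perelman's stability theorem, and under a lower bound on the $1$-isotropic curvature, by Ricci flow. Each of the two bounds implies ours. As applications, we obtain a finiteness theorem and a diameter sphere theorem.
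\end{abstract}

\maketitle

\section{Introduction}

A basic question about Gromov-Hausdorff limits is which lower curvature bounds force a volume non-collapsed limit to be a manifold. For the sectional curvature, the answer is given by Perelman's stability theorem \cite{Kapovitch}, which refines the finiteness theorem of Grove-Petersen-Wu \cite{GPW}. For the Ricci curvature, Cheeger-Colding \cite{CC96,CC97} showed that the limit is a manifold away from a set of codimension two. One cannot expect a manifold everywhere: rescalings of the Eguchi-Hanson metric converge to $\R^4/\{\pm1\}$.

Dimension three is exceptional. There a Ricci lower bound is enough, as was proved with the Ricci flow by Simon \cite{Simon} and Simon-Topping \cite{ST}, and later without the flow by Bru\`e-Pigati-Semola \cite{BPS}. The flow method was carried to higher dimensions by Bamler, Cabezas-Rivas and Wilking \cite{BCW}, Lai \cite{Lai} and McLeod-Topping \cite{MT}. They replace the Ricci curvature by the $1$-isotropic curvature $\mathrm{IC}_1$. In the compact case, Lee \cite{Lee} relaxed the point-wise bound on $\mathrm{IC}_1$ to a strong Kato-type bound.

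The curvature $\mathrm{IC}_1$ enters these works because its lower bound survives along the flow. It is therefore natural to ask how much of it the conclusion needs. Recall that for $n\geq 4$, the bound $\mathrm{IC}_1\geq -1$ means that
\begin{equation}\label{eq:IC1}
R_{1313}+R_{2323}+\lambda^2(R_{1414}+R_{2424})-2\lambda R_{1234}\geq -2(1+\lambda^2)
\end{equation}
for all orthonormal four-frames and all $\lambda\in[0,1]$. We will show that for $n\geq5$, the case $\lambda=0$ is sufficient.

\begin{defn}
Let $1\leq k\leq n-1$. We write $\Ric_k\geq -k\kappa$ if the sectional curvatures satisfy
$$\sum_{a=1}^k K(u,e_a)\geq -k\kappa$$
for all orthonormal vectors $u,e_1,\dots,e_k$.
\end{defn}

Thus $\Ric_1$ is the sectional curvature and $\Ric_{n-1}$ is the Ricci curvature. Each of $K\geq-1$ and $\mathrm{IC}_1\geq -1$ implies $\Ric_2\geq -2$. When $n=3$, the bound $\Ric_2\geq-2$ is a Ricci lower bound. For $n\geq4$ it provides neither Toponogov's theorem nor a known uniform existence time for the Ricci flow. Our substitute for these tools is the following.

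\begin{thm}\label{thm:handle}
For $n\geq 3$ and $v>0$, there is $C=C(n,v)$ with the following property. Let $(M^n,g)$ be complete with $\Ric_k\geq -k$ for some $1\le k\le n-1$, and let $\Vol\, B(p,1)\geq v$. Then for every $r\in(0,C^{-1}]$, there is a compact connected smooth domain $\Omega$ with
$$B(p,r)\subset \Omega\subset B(p,Cr)$$
which is built from handles of index at most $k-1$.
\end{thm}

For $k=2$, the domain $\Omega$ is a thickened graph. From this we deduce our main result.

\begin{thm}\label{thm:main}
Suppose $(M_i^n,g_i,x_i)$ is a sequence of complete connected manifolds such that
\begin{enumerate}
\item[(a)] $\Ric_2(g_i)\geq -2$;
\item[(b)] $\Vol\, B(x_i,1)\geq v>0$;
\item[(c)] $(M_i,g_i,x_i)$ converges to $(X,d,x)$ in the pointed Gromov-Hausdorff sense.
\end{enumerate}
If $n\geq 5$, then $X$ is a topological $n$-manifold. If in addition $X$ is compact, then for all large $i$ there are homeomorphisms $M_i\to X$ which are $\e_i$-Gromov-Hausdorff approximations, with $\e_i\to0$. In particular, $X$ is then homeomorphic to a smooth manifold.

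If $n=4$, then $X\times\R$ is a topological $5$-manifold.
\end{thm}

Together with \cite{ST}, this shows that non-collapsed limits under a lower bound on $\Ric_2$ are manifolds in every dimension $n\neq4$.

\begin{rem}
When $n=4$, we do not know whether $X$ itself is a manifold. The Eguchi-Hanson example shows that the statement for $n=4$ fails if $\Ric_2$ is replaced by $\Ric_3$. Our curvature assumption is point-wise, so Theorem~\ref{thm:main} does not contain the Kato-type result of \cite{Lee}. Unlike the Ricci flow, our method gives no H\"older estimate for the homeomorphisms.
\end{rem}

As a first application, the theorem of \cite{GPW} extends from $\Ric_1$ to $\Ric_2$.

\begin{cor}\label{cor:finite}
Let $n\geq4$ and $v,D>0$. The closed $n$-manifolds with $\Ric_2\geq-2$, volume at least $v$ and diameter at most $D$ fall into finitely many homeomorphism types. If $n\geq5$, they fall into finitely many diffeomorphism types.
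\end{cor}

Under a Ricci lower bound alone, this is false for $n=4$ by Perelman's examples \cite{Perelman}. The second application concerns cones and suspensions.

\begin{cor}\label{cor:sphere}
Let $n\geq5$.
\begin{enumerate}
\item[(a)] Every tangent cone of the space $X$ in Theorem~\ref{thm:main} is homeomorphic to $\R^n$.
\item[(b)] For $v,\Lambda>0$, there is $\e(n,v,\Lambda)>0$ such that a closed $n$-manifold with $\Ric\geq n-1$, $\Ric_2\geq-\Lambda$, volume at least $v$ and diameter at least $\pi-\e$ is homeomorphic to $\mathbb{S}^n$.
\end{enumerate}
\end{cor}

The bound on $\Ric_2$ in (b) cannot be dropped, by the examples of Anderson \cite{AndersonDiam} and Otsu \cite{Otsu}.

We now describe the proof and its sources. The passage from $k$-convex functions to handles of index less than $k$ goes back to Sha \cite{Sha} and Wu \cite{Wu}. Shen \cite{Shen} applied it to Busemann functions on open manifolds with positive $\Ric_k$. With a negative lower bound, distance functions do not have the right sign, and we obtain the convex function indirectly. By a Hahn-Banach argument of the kind used by Harvey-Lawson \cite{HL}, the only obstruction is a compact set which obeys the maximum principle for $k$-dimensional minimal varieties, cf. \cite{White}. We prove a comparison theorem for the distance to such a set, in the spirit of the tube estimates in \cite{HK,Chahine}. It is incompatible with non-collapsing.

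For $k=2$, Anderson's covering argument \cite{Anderson} then gives uniform local contractibility, which in dimension three is due to Zhu \cite{Zhu}. The local topology under lower bounds on $\Ric_k$ is also the subject of a recent preprint of Reiser-Zarei \cite{RZ}. We do not use it, and we claim no priority for the purely homotopical consequences of Theorem~\ref{thm:handle}.

Local contractibility only makes $X$ a homology manifold. To show that it is a manifold, we verify Edwards' disjoint discs property. Recognition theorems have been used in a similar way for Ricci limits of dimension three in \cite{BPS}, and for upper curvature bounds in \cite{LN}. The device of coning small loops to separated vertices is familiar from the double suspension theorem \cite{Cannon}. In our setting, the almost conical structure of $X$ moves one disc so that it meets a given piece of the singular set only in tiny separated balls. Theorem~\ref{thm:handle} then moves the other disc off these balls.

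\section{The intermediate Ricci bound and implications}

All manifolds are connected. By averaging, $\Ric_k\geq-k\kappa$ implies $\Ric\geq-(n-1)\kappa$, so the theory of Cheeger-Colding is available. Let $V(r)$ be the volume of an $r$-ball in hyperbolic $n$-space, and put
$$\theta(y,r)=\frac{\cH^n(B(y,r))}{V(r)},\qquad \theta(y)=\lim_{r\to0}\theta(y,r).$$

\begin{prop}[\cite{CC96,CC97,Colding}]\label{prop:CC}
Let $(X,x)$ be a pointed limit of complete manifolds $(M_i^n,x_i)$ with $\Ric\geq-(n-1)\kappa_i$, $0\le\kappa_i\leq1$, and $\Vol\, B(x_i,1)\geq v>0$.
\begin{enumerate}
\item[(a)] The volume measures converge to $\cH^n$, and $X$ has Hausdorff dimension $n$. The function $\theta(y,r)$ is positive, at most $1$, continuous in $y$ and non-increasing in $r$. In particular, $\theta(y)$ is lower semi-continuous.
\item[(b)] There is $\eta=\eta(n)>0$ such that the open set $\{\theta>1-\eta\}$ is a non-empty topological $n$-manifold.
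\item[(c)] If $\kappa_i\to0$ and $r^{-n}\cH^n(B(y,r))$ is independent of $r$, then $X$ is a metric cone with vertex $y$. Write $X=\R^m\times C(Z)$ with $m$ maximal. Then every vertex of $X$ lies on the axis $\R^m\times\{o\}$. Unless $X=\R^n$, we have $m\leq n-2$ and $Z$ is path connected.
\end{enumerate}
\end{prop}

We use the bound on $\Ric_k$ only once, in the comparison theorem below. For a $k$-plane $P\subset T_yM$, we write $\tr_P\nabla^2\varphi$ for the trace of the Hessian of $\varphi$ on $P$.

\begin{defn}
Let $\Sigma\subset M$ be compact. A point $y\in\Sigma$ is $k$-minimal if the following holds. Whenever $\varphi$ is smooth near $y$, $\nabla\varphi(y)\neq0$ and $\varphi|_\Sigma$ has a local maximum at $y$, there is a $k$-plane $P\perp\nabla\varphi(y)$ with $\tr_P\nabla^2\varphi\leq0$.
\end{defn}

No regularity is assumed of $\Sigma$.

\begin{lma}\label{lma:Laplace}
Let $(M^n,g)$ be complete with $\Ric_k\geq-k\kappa$, $\kappa\geq0$. Let $\Sigma$ be a non-empty compact set and $\rho=d(\cdot,\Sigma)$. Suppose $G\subset M\setminus\Sigma$ is open, and every point of $G$ has a nearest point in $\Sigma$ which is $k$-minimal. Then
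\begin{equation}\label{eq:Laplace}
\Delta\rho\leq\frac{n-1-k\mathbf{1}_G}{\rho}+(n-1)\kappa\rho
\end{equation}
on $M\setminus\Sigma$ in the sense of distributions.
\end{lma}

\begin{proof}
The function $\rho$ is locally semi-concave on $M\setminus\Sigma$. It is therefore twice differentiable almost everywhere, and the singular part of $\Delta\rho$ is non-positive. So it suffices to bound $\Delta\psi(q)$ by the right side of \eqref{eq:Laplace} whenever $\psi$ is smooth near $q$, $\psi\leq\rho$ and $\psi(q)=\rho(q)$.

Let $\gamma:[0,\ell]\to M$ be a unit speed minimizing geodesic from a nearest point $y\in\Sigma$ to $q$. If $q\in G$, we take $y$ to be $k$-minimal. Since $\psi\leq d(y,\cdot)$ with equality at $q$, the first variation formula gives $\nabla\psi(q)=\gamma'(\ell)$. Extending $\gamma$ past $q$, we have $\psi(\gamma(s))\leq s$, so $\nabla^2\psi(\gamma',\gamma')\leq0$ at $q$. For a parallel unit field $E\perp\gamma'$, the second variation formula for the field $(s/\ell)E$ gives
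\begin{equation}\label{eq:normal}
\nabla^2\psi(E,E)\leq\frac1\ell-\int_0^\ell\frac{s^2}{\ell^2}K(\gamma',E)\,ds.
\end{equation}
Summing over an orthonormal frame proves the estimate when $q\notin G$.

Now let $q\in G$. For small $w\in T_yM$, let $w(s)$ be its parallel transport along $\gamma$, and let $c_w(s)=\exp_{\gamma(s)}w(s)$. Define a smooth function near $y$ by
$$\varphi(\exp_yw)=\psi(c_w(\ell))-\mathrm{Length}(c_w).$$
If $\exp_yw\in\Sigma$, then $\psi(c_w(\ell))\leq\rho(c_w(\ell))\leq\mathrm{Length}(c_w)$. Hence $\varphi\leq0=\varphi(y)$ on $\Sigma$ near $y$. The variation formulas give $\nabla\varphi(y)=\gamma'(0)$ and, for $E$ as above,
$$\nabla^2\varphi(E(0),E(0))=\nabla^2\psi(E(\ell),E(\ell))+\int_0^\ell K(\gamma',E)\,ds.$$
Since $y$ is $k$-minimal, there are parallel orthonormal fields $E_1,\dots,E_k$, normal to $\gamma'$, such that
$$\sum_{a=1}^k\nabla^2\psi(E_a,E_a)\leq-\int_0^\ell K_P\,ds,\qquad K_P:=\sum_{a=1}^kK(\gamma',E_a).$$
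We add \eqref{eq:normal} for the remaining $n-1-k$ normal directions and obtain
$$\Delta\psi(q)\leq\frac{n-1-k}{\ell}-\int_0^\ell\left[\Big(1-\frac{s^2}{\ell^2}\Big)K_P+\frac{s^2}{\ell^2}\Ric(\gamma',\gamma')\right]ds.$$
The integrand is at least $-(n-1)\kappa$. This proves \eqref{eq:Laplace}.
\end{proof}

The gain of $k/\rho$ prevents $G$ from filling a definite proportion of the volume at many scales.

\begin{lma}\label{lma:volume}
In the setting of Lemma~\ref{lma:Laplace}, suppose $\Sigma\subset\overline{B}(p,1)$, and write $d_p=d(p,\cdot)$. Then for every $\Lambda>3$,
$$\int_{G\cap\{3<d_p<\Lambda\}}(2d_p)^{-n}\,d\mathrm{vol}\leq\Vol\, B(p,3)+(n-1)\kappa\,\Vol\, B(p,\Lambda+3).$$
\end{lma}

\begin{proof}
Let $\zeta$ be the piecewise linear function which equals $1$ on $[2,\Lambda+1]$ and vanishes outside $[1,\Lambda+2]$. We test \eqref{eq:Laplace} with $\zeta(\rho)\rho^{1-n}$. Since $|\nabla\rho|=1$ almost everywhere off $\Sigma$, the terms $(n-1)\int\zeta\rho^{-n}$ on the two sides cancel. What remains is
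$$k\int_G\zeta(\rho)\rho^{-n}\leq\int_M\zeta'(\rho)\rho^{1-n}+(n-1)\kappa\int_M\zeta(\rho)\rho^{2-n}.$$
We have $\zeta'\leq\mathbf{1}_{[1,2]}$, and $\rho\geq1$ on the support of $\zeta(\rho)$. The lemma follows from $|\rho-d_p|\leq1$.
\end{proof}

\section{Convex functions and handlebody neighbourhoods}

In this section we prove Theorem~\ref{thm:handle}. We start with an alternative which needs no curvature assumption.

\begin{lma}\label{lma:dual}
Let $(M,g)$ be complete, $p\in M$ and $0<r<1$. Suppose that $S=\{d_p=1\}$ is non-empty. Then at least one of the following holds.
\begin{enumerate}
\item[(a)] There is $f\in C^2(M)$ such that $f<0$ on $\overline{B}(p,r)$, $f>0$ on $S$, and $\tr_P\nabla^2f>0$ for every $k$-plane $P$ over $\overline{B}(p,1)$.
\item[(b)] There is a non-empty compact set $\Sigma\subset\overline{B}(p,1)$ all of whose points are $k$-minimal.
\item[(c)] There is a compact set $\Sigma\subset\overline{B}(p,1)$ which meets $S$, such that all points of $\Sigma\setminus\overline{B}(p,r)$ are $k$-minimal.
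\end{enumerate}
\end{lma}

\begin{proof}
Let $\pi:\mathcal{G}\to\overline{B}(p,1)$ be the compact bundle of $k$-planes. The triples $(\tr_P\nabla^2f,-f,f)$ with $f\in C^2(M)$ form a linear subspace of
$$C(\mathcal{G})\oplus C(\overline{B}(p,r))\oplus C(S).$$
If (a) fails, this subspace misses the open convex cone of triples of strictly positive functions. By the Hahn-Banach and Riesz theorems, there are non-negative measures $W,\mu,\nu$ on $\mathcal{G}$, $\overline{B}(p,r)$ and $S$, not all zero, such that
\begin{equation}\label{eq:dual}
\int\tr_P\nabla^2f\,dW+\int f\,d\nu=\int f\,d\mu\qquad\text{for all }f\in C^2(M).
\end{equation}
Put $\Sigma=\pi(\supp W)\cup\supp\mu\cup\supp\nu$.

We claim that every $y\in\Sigma\setminus\supp\mu$ is $k$-minimal. Otherwise there is $\varphi$ such that $\varphi|_\Sigma$ has a local maximum at $y$, and $\tr_P\nabla^2\varphi>0$ for all $k$-planes $P\perp\nabla\varphi(y)$. By compactness, if $N$ is large, then $\tr_P(\nabla^2\varphi+N\,d\varphi\otimes d\varphi)>0$ for all $k$-planes at $y$. Set
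$$\tilde\varphi=e^{N\varphi}-d(y,\cdot)^4.$$
On a small closed ball $U$ around $y$, disjoint from $\supp\mu$, we then have $\tr_P\nabla^2\tilde\varphi>0$ for all $P$. Moreover, $y$ is the only maximum point of $\tilde\varphi$ on $\Sigma\cap U$.

Choose $c<\tilde\varphi(y)$ such that $\Sigma\cap U\cap\{\tilde\varphi\geq c\}$ lies in the interior of $U$. Let $\chi\geq0$ be a cutoff function which is supported in the interior of $U$ and equals $1$ near this compact set. Put $f=\chi\cdot(\tilde\varphi-c)_+^3$. Then $f\geq0$, and $\tr_P\nabla^2f\geq0$ for every $P$ over $\Sigma$. Both inequalities are strict at $y$. Since $y\in\pi(\supp W)\cup\supp\nu$, the left side of \eqref{eq:dual} is positive, while the right side is zero. This proves the claim.

If $\nu\neq0$, then (c) holds. If $\nu=0$, then $f\equiv1$ in \eqref{eq:dual} gives $\mu=0$, and (b) holds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:handle}]
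We may fix $k$. Suppose the theorem fails for $(M_i,g_i,p_i)$, with constants $C_i\to\infty$ and radii $r_i\leq C_i^{-1}$.

We first choose a conical scale. By volume comparison, $\theta(p_i,s)$ is non-increasing in $s$ and lies in $[c(n,v),1]$ for $s\leq1$. Divide $[r_i,C_ir_i]$ into $N_i\to\infty$ intervals whose endpoints have a common ratio tending to infinity. On one of them, $\theta(p_i,\cdot)$ varies by at most $N_i^{-1}$. Let $R_i$ be the geometric mean of its endpoints. Then $R_i\to0$, $r_i/R_i\to0$ and $R_i<C_ir_i$.

Rescale so that $R_i$ becomes $1$, keeping the same notation. Now $\Ric_k\geq-k\kappa_i$ with $\kappa_i\to0$, and $r_i\to0$. By Proposition~\ref{prop:CC}, a subsequence converges to a metric cone $(Y,o)$, with convergence of volume. In particular, $S_i=\{d_{p_i}=1\}$ is non-empty for large $i$.

Suppose that (a) of Lemma~\ref{lma:dual} holds for some $i$. After a small perturbation, $f$ is a smooth Morse function with $0$ as a regular value. The set $\{f\leq0\}\cap\overline{B}(p_i,1)$ is a compact domain in $B(p_i,1)$. Its critical points have index at most $k-1$, since otherwise $\nabla^2f$ would have negative trace on some $k$-plane. The component containing $B(p_i,r_i)$ is a domain as in the theorem, contrary to our assumption.

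Hence (b) or (c) holds for every large $i$, with a set $\Sigma_i$. Choose $z_i\in S_i$, taking $z_i\in\Sigma_i$ in case (c), and put
$$G_i=\{q\notin\Sigma_i: d(q,z_i)<d(q,p_i)-r_i\}.$$
In case (c), a point of $\Sigma_i$ nearest to $q\in G_i$ cannot lie in $\overline{B}(p_i,r_i)$. So in both cases Lemma~\ref{lma:volume} applies to $\Sigma_i$ and $G_i$.

We may assume $z_i\to z\in Y$, where $d(o,z)=1$. Write $|q|=d(o,q)$ and let
$$U_\Lambda=\{q\in Y: 3<|q|<\Lambda,\ \angle(q,z)<\pi/4\}.$$
By the cosine law, $d(q,z)<|q|-\frac14$ on $U_\Lambda$. Thus points of $M_i$ which converge to a point of $U_\Lambda$ eventually lie in $G_i$. Letting $i\to\infty$ in Lemma~\ref{lma:volume}, we get
$$\int_{U_\Lambda}(2|q|)^{-n}\,d\cH^n\leq\cH^n(B(o,3))\qquad\text{for every }\Lambda>3.$$
The measure $\cH^n$ has full support and is homogeneous of degree $n$ under dilations. The left side is therefore a positive multiple of $\log(\Lambda/3)$. This is impossible for large $\Lambda$.
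\end{proof}

\section{Contractibility along convergent sequences}

From now on we only use a Ricci lower bound and the conclusion of Theorem~\ref{thm:handle} for $k=2$. By a \emph{handlebody} we mean a compact connected smooth manifold $\Omega$ built from handles of index $0$ and $1$. It deformation retracts onto its core graph $\Gamma$, and $\Omega\setminus\Gamma$ retracts onto $\partial\Omega$.

\begin{defn}\label{defn:adm}
A sequence of complete manifolds $(M_i^n,x_i)$ is admissible if
\begin{enumerate}
\item[(a)] $\Ric\geq-(n-1)$ and $\inf_i\Vol\, B(x_i,1)>0$;
\item[(b)] for every $R$, there is $C$ such that for all $i$, all $p\in B(x_i,R)$ and all $r\leq C^{-1}$, some handlebody $\Omega$ satisfies $B(p,r)\subset\Omega\subset B(p,Cr)$.
\end{enumerate}
\end{defn}

We call a region \emph{$C$-contractible} if every ball $B(p,r)$ with centre in the region and $r\leq C^{-1}$ is contractible in $B(p,Cr)$.

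\begin{prop}\label{prop:contract}
If $(M_i,x_i)$ is admissible, then for every $R$ the balls $B(x_i,R)$ are $C$-contractible, with $C$ independent of $i$.
\end{prop}

\begin{proof}
Let $p\in B(x_i,R)$ and let $r$ be small. Take a handlebody $\Omega$ with $B(p,r)\subset\Omega\subset B(p,Cr)$. By volume comparison, there is an integer $N$, independent of $i,p,r$, such that $N\cdot\Vol\, B(p,r/2)>V(r)$.

Suppose a loop at $p$ of length less than $r/(2N)$ is non-trivial in $\pi_1(\Omega)$. This group is free, so the loop has infinite order. In the universal cover of $\Omega$, the ball $B(\tilde p,r)$ then contains at least $N$ lifts of every point of $B(p,r/2)$. This ball does not meet the boundary, so its volume is at most $V(r)$ by Bishop's inequality. This contradicts the choice of $N$.

The group $\pi_1(B(p,s),p)$ is generated by loops of length less than $3s$. So for $s=r/(6N)$, the inclusion $B(p,s)\to\Omega$ is trivial on $\pi_1$. Since $\Omega$ is aspherical, the inclusion is null-homotopic.
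\end{proof}

We recall the standard consequences of such a bound, see \cite{Petersen}. Let $Q$ be a compact metric space of covering dimension at most $m$, and consider maps from $Q$ into a $C$-contractible region. Maps can be extended over a simplicial complex one skeleton at a time, and diameters grow by a bounded factor at each step. Applying this to the nerve of a fine cover of $Q$ gives the following, for small $s>0$ and some $C'=C'(m,C)$.
\begin{enumerate}
\item[(E1)] A possibly discontinuous map which sends all sufficiently close pairs of points to $s$-close pairs is $C's$-close to a continuous map.
\item[(E2)] Two continuous $s$-close maps are joined by a homotopy whose tracks have diameter at most $C's$, provided that $Q$ is a polyhedron or the target is a manifold.
\end{enumerate}

\begin{lma}\label{lma:maps}
Let $(X,x)$ be the limit of an admissible sequence, with the convergence realized in a common complete metric space. Fix $R>0$. Along a subsequence, there are continuous maps
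$$\phi_i:\overline{B}(x_i,R)\to X,\qquad \psi_i:\overline{B}(x,R)\to M_i$$
which move points by $o(1)$. On the balls of radius $R-1$, the maps $\phi_i\psi_i$ and $\psi_i\phi_i$ are homotopic to the inclusions, with tracks of diameter $o(1)$. Moreover, every bounded subset of $X$ is $C$-contractible for some $C$.
\end{lma}

\begin{proof}
This is the argument of \cite{Petersen}, applied on bounded sets. Pass to a subsequence along which the balls of radius $R+2$ converge at rate $2^{-i}$. All the spaces have covering dimension at most $n$. By (E1), there are continuous maps $\psi_i$ and $\Phi_i:\overline{B}(x_i,R+1)\to M_{i+1}$ which move points by $O(2^{-i})$. For large $i$, the compositions $\Phi_j\circ\dots\circ\Phi_i$ are defined on $\overline{B}(x_i,R)$. As $j\to\infty$, they converge uniformly to a continuous map $\phi_i$ into $X$, and $\phi_i=\phi_{i+1}\Phi_i$ wherever both sides are defined.

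By (E2), $\psi_i\phi_i$ is homotopic to the inclusion and $\Phi_i\psi_i$ is homotopic to $\psi_{i+1}$, with tracks $O(2^{-i})$. The second homotopy shows that $\phi_i\psi_i$ is homotopic to $\phi_{i+1}\psi_{i+1}$ with tracks $O(2^{-i})$. Concatenating these homotopies joins $\phi_i\psi_i$ to the inclusion.

To contract a small ball in $X$, we deform it to its image under $\phi_i\psi_i$ for large $i$. We then apply $\phi_i$ to the contraction in $M_i$ given by Proposition~\ref{prop:contract}.
\end{proof}

Thus $X$ is locally compact, finite dimensional and locally contractible. It is therefore a Euclidean neighbourhood retract (ENR). For compact limits, the next statement is in \cite{GPW}.

\begin{prop}\label{prop:homology}
The limit $X$ of an admissible sequence is a homology $n$-manifold. That is, $H_*(X,X\setminus\{y\})\cong H_*(\R^n,\R^n\setminus\{0\})$ for all $y\in X$.
\end{prop}

\begin{proof}
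Let $p_i\to y$. Write $H_q(X|s)=H_q(X,X\setminus\overline{B}(y,s))$, and define $H_q(M_i|s)$ in the same way with centre $p_i$. The group to be computed is the direct limit of $H_q(X|s)$ under the restriction maps as $s\to0$. For fixed small $s$ and large $i$, Lemma~\ref{lma:maps} and excision give maps
$$\psi_{i*}:H_q(X|s)\to H_q(M_i|s/2),\qquad\phi_{i*}:H_q(M_i|s)\to H_q(X|s/2).$$
They commute with restriction, and their compositions are restriction maps.

A ball of fixed radius around $p_i$ is contractible in $M_i$, hence orientable. Let $o_i\in H_n(M_i|s)$ be the orientation classes, which have infinite order. By duality, $H_q(M_i|s)\cong\check H^{n-q}(\overline{B}(p_i,s))$. So by Proposition~\ref{prop:contract}, for a uniform $C$, the image of $H_q(M_i|s)\to H_q(M_i|s/C)$ is $\mathbb{Z}o_i$ if $q=n$ and is zero otherwise.

Fix a small $s_0$ and put $c_i=\phi_{i*}o_i\in H_n(X|s_0)$. For each $s\leq s_0$ and all $i\geq i(s)$, the restriction
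$$H_q(X|s)\to H_q(X|s/4C)$$
vanishes if $q\neq n$, and has image in $\mathbb{Z}c_i$ if $q=n$. Fix $j\geq i(s_0)$. Then every $c_i$ is a multiple of $c_j$ in $H_n(X|s_0/4C)$. Hence the direct limit vanishes for $q\neq n$ and is generated by $c_j$ for $q=n$. If $mc_j=0$ in the limit, then for some small $s$ we have $mc_i=0$ in $H_n(X|s)$ for all large $i$. Applying $\psi_{i*}$ gives $mo_i=0$, so $m=0$.
\end{proof}

\section{Manifold structure of the limit}

Let $\mathbb{D}$ be the closed $2$-disc. A metric space has the \emph{disjoint discs property} if any two continuous maps from $\mathbb{D}$ can be uniformly approximated by continuous maps with disjoint images. We will use two results.
\begin{itemize}
\item (Quinn \cite{Quinn83,Quinn87}) If a connected ENR homology $n$-manifold, $n\geq5$, has a non-empty open subset which is a manifold, then it is the image of an $n$-manifold under a proper cell-like map.
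\item (Edwards \cite{Edwards}, see \cite{Daverman}) If such an image has the disjoint discs property, then it is a topological manifold.
\end{itemize}

\begin{thm}\label{thm:recognition}
If $n\geq5$, the limit $(X,x)$ of an admissible sequence $(M_i^n,x_i)$ is a topological $n$-manifold.
\end{thm}

Fix $R>0$. Let $C_0\geq1$ be such that $B(x,R+2)$ is $C_0$-contractible and Definition~\ref{defn:adm}(b) holds on $B(x_i,R+2)$ with constant $C_0$. Put $\lambda=1/(5C_0)$. For $\delta,\sigma\in(0,1)$, define
$$A(\delta,\sigma)=\{y\in\overline{B}(x,R):\ \theta(y)\leq1-\eta,\ \ \theta(y)-\theta(y,\sigma)\leq\delta\}.$$
This set is compact, by Proposition~\ref{prop:CC}(a). For each fixed $\delta$, the sets $A(\delta,1/j)$, $j\geq2$, cover $\overline{B}(x,R)\cap\{\theta\leq1-\eta\}$.

\begin{lma}\label{lma:local}
There are $\e_0,\e,\delta\in(0,1)$ and $L\geq3$ with the following properties. Let $\sigma\in(0,1)$, $A=A(\delta,\sigma)$, $0<r\leq\delta\sigma$ and $L'=3C_0L+3L+1$.
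\begin{enumerate}
\item[(i)] Every ball of radius $r$ contains a point $z$ with $d(z,A)\geq\e_0r$.
\item[(ii)] If $d(z,A),d(z',A)\geq\e_0r$ and $d(z,z')\leq3r$, then $z$ and $z'$ are joined by a path of length at most $Lr$ which stays at distance at least $\e r$ from $A$.
\item[(iii)] Let $a\in A$. Let $\gamma$ be a loop in $B(a,L'r)$ of length at most $3Lr$ which stays at distance at least $\e r$ from $A$. Then $\gamma$ bounds a singular disc in $B(a,(L'+2)r)$ whose image meets $A$ only inside $B(a,\lambda r)$.
\end{enumerate}
\end{lma}

\begin{proof}
We prove the three statements in turn, each for all sufficiently small $\delta$. All three proofs are by contradiction and use the same blow-up.

Suppose that $\delta_j\to0$, $A_j=A(\delta_j,\sigma_j)$, $r_j\leq\delta_j\sigma_j$ and $a_j\in A_j$. Along a subsequence, $X_j=(X,r_j^{-1}d,a_j)$ converges to a space $(Y,o)$, and $A_j$ converges on bounded sets to a closed set $A_\infty\ni o$. By a diagonal argument, $Y$ is a non-collapsed limit of manifolds whose Ricci lower bounds tend to zero. At each point of $A_\infty$, the Euclidean volume ratio of $Y$ is independent of the radius and is at most $1-\eta$. By Proposition~\ref{prop:CC}(c),
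$$Y=\R^m\times C(Z),\qquad A_\infty\subset\Pi:=\R^m\times\{o\},$$
where $m\leq n-2$ and $Z$ is path connected. Hence $\Pi$ is nowhere dense. Moreover, $Y\setminus\Pi$ is path connected, and so is $B\setminus\Pi$ for every ball $B$ centred on $\Pi$.

(i) If this fails with $\e_0=1/j$, we choose $a_j$ within $r_j/j$ of the centre of the offending ball. In the limit, $A_\infty$ contains a ball. This is impossible.

(ii) Suppose this fails with $\e=1/j$ and $L=j$, for points $z_j,z_j'$. A minimizing geodesic between them passes within $r_j/j$ of some $a_j\in A_j$. After blowing up at $a_j$, the two points converge to $z,z'\in Y\setminus A_\infty$. These can be joined in $Y\setminus A_\infty$: leave $\Pi$ along orthogonal rays if necessary, and then use the connectedness of $Y\setminus\Pi$. The resulting path has positive distance from $A_\infty$. Approximating it by broken geodesics in $X_j$, we obtain paths from $z_j$ to $z_j'$ of bounded length which stay a fixed distance from $A_j$. This is a contradiction for large $j$.

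(iii) Suppose this fails for $a_j$ and $\gamma_j$. When parametrized with constant speed, the loops $\gamma_j$ subconverge uniformly to a loop $\gamma$ in $\overline{B}(o,L')$. Since $\Pi$ is nowhere dense and does not separate balls, $\gamma$ can be uniformly approximated by a loop $\tilde\gamma$ in $Y\setminus\Pi$. Dilating $\tilde\gamma$ towards $o$ gives a map $h:\mathbb{D}\to B(o,L'+1)$ which meets $\Pi$ only at $o$.

The spaces $X_j$ are $C_0$-contractible on the regions concerned. By (E1), there are continuous maps $h_j:\mathbb{D}\to X_j$ converging uniformly to $h$. The compact set $h(\mathbb{D})\setminus B(o,\lambda/2)$ is disjoint from $A_\infty$. So for large $j$, the image of $h_j$ meets $A_j$ only inside the ball of radius $\lambda$ around $a_j$ in $X_j$. If $\tilde\gamma$ was chosen close enough to $\gamma$, then (E2) joins $\gamma_j$ to $h_j|_{\partial\mathbb{D}}$ by a homotopy with tracks of diameter less than $\e$. This homotopy misses $A_j$. Together with $h_j$, it gives the disc that was assumed not to exist.
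\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:recognition}]
By Lemma~\ref{lma:maps}, Proposition~\ref{prop:homology}, Proposition~\ref{prop:CC}(b) and the theorems of Quinn and Edwards, it suffices to prove the disjoint discs property.

Let $\mathcal{M}$ be the space of pairs of continuous maps $f_1,f_2:\mathbb{D}\to B(x,R)$, with the uniform topology. It is open in a complete metric space, so it is a Baire space. For a compact set $A$, the set
$$\mathcal{M}(A)=\{(f_1,f_2)\in\mathcal{M}: f_1(\mathbb{D})\cap f_2(\mathbb{D})\cap A=\emptyset\}$$
is open. Take $\delta$ from Lemma~\ref{lma:local}. The ball $\overline{B}(x,R)$ is covered by the sets $A(\delta,1/j)$ together with countably many compact sets, each lying in a Euclidean chart of $\{\theta>1-\eta\}$. Since $R$ is arbitrary, it is enough to show that $\mathcal{M}(A)$ is dense for each of these sets.

If $A$ lies in a chart, this follows from general position in $\R^n$, because $2+2<n$. So let $A=A(\delta,\sigma)$ be non-empty, let $(f_1,f_2)\in\mathcal{M}$, and let $r\leq\delta\sigma$ be very small. Choose a maximal $r$-separated subset $\{a_1,\dots,a_N\}$ of $A$, and put
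$$U=\bigcup_{l=1}^NB(a_l,\lambda r).$$

\medskip\noindent
{\bf Step 1.} \emph{There is a map $\tilde f_1$, within $O(r)$ of $f_1$, such that $\tilde f_1(\mathbb{D})\cap A\subset U$.}

Triangulate $\mathbb{D}$ so that $f_1$ maps each simplex to a set of diameter at most $r$. Using Lemma~\ref{lma:local}(i), send each vertex $w$ to a point of $B(f_1(w),r)$ at distance at least $\e_0r$ from $A$. Extend over the edges by (ii). The boundary of each triangle is now a loop of length at most $3Lr$, at distance at least $\e r$ from $A$.

If $z$ is a vertex of this loop, then the loop is contractible in $B(z,3C_0Lr)$. When this ball misses $A$, we fill the triangle by such a contraction. Otherwise the loop lies in $B(a_l,L'r)$ for some $l$, and we fill the triangle by (iii). This defines $\tilde f_1$.

\medskip\noindent
{\bf Step 2.} \emph{There is a map $\tilde f_2$, within $2r$ of $f_2$, such that $\tilde f_2(\mathbb{D})\cap U=\emptyset$.}

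Take the maps $\phi_i,\psi_i$ of Lemma~\ref{lma:maps} on balls of radius $R+2$. Let $i$ be so large that they move points by much less than $\lambda r$. Choose handlebodies $\Omega_l\subset M_i$ with
$$B(\psi_i(a_l),2\lambda r)\subset\Omega_l\subset B(\psi_i(a_l),2C_0\lambda r).$$
Since $2C_0\lambda=2/5$, they are pairwise disjoint and have diameter less than $r$.

Because $2+1<n$, an arbitrarily small perturbation of $\psi_i\circ f_2$ misses their core graphs $\Gamma_l$. We compose this map with the retractions $\Omega_l\setminus\Gamma_l\to\partial\Omega_l$, extended by the identity outside the $\Omega_l$. The result misses every ball $B(\psi_i(a_l),2\lambda r)$. Its composition with $\phi_i$ is the required map $\tilde f_2$.

\medskip
For small $r$, the pair $(\tilde f_1,\tilde f_2)$ lies in $\mathcal{M}(A)$, and it converges to $(f_1,f_2)$ as $r\to0$. Hence $\mathcal{M}(A)$ is dense.
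\end{proof}

We can now prove the results stated in the introduction.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By volume comparison, the unit balls with centre in $B(x_i,R)$ have volume at least $v(n,v,R)>0$. So the sequence is admissible by Theorem~\ref{thm:handle} with $k=2$. For $n\geq5$, Theorem~\ref{thm:recognition} shows that $X$ is a manifold.

If $\Omega$ is a handlebody and $I$ is a compact interval, then $\Omega\times I$ is a handlebody once its corners are rounded. Hence the sequence $M_i\times\R$ is also admissible. For $n=4$, Theorem~\ref{thm:recognition} applies to it and shows that $X\times\R$ is a manifold.

Finally, let $n\geq5$ and let $X$ be compact. Then $M_i$ is closed for large $i$. The $\alpha$-approximation theorem of Chapman-Ferry \cite{CF} states the following. For every $\e>0$, there is $\delta>0$ such that a homotopy equivalence from a closed $n$-manifold to $X$, whose homotopies have tracks of diameter less than $\delta$ when measured in $X$, is $\e$-close to a homeomorphism. By Lemma~\ref{lma:maps}, this applies to $\phi_i$ along a subsequence, and gives homeomorphisms which are $o(1)$-Gromov-Hausdorff approximations. The same argument applies to any subsequence of the $M_i$. So such homeomorphisms exist for all large $i$.
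\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:finite}]
The class is precompact in the Gromov-Hausdorff topology and is uniformly non-collapsed. For $n\geq5$, Theorem~\ref{thm:main} shows that every sequence in it has a subsequence of mutually homeomorphic manifolds. So there are finitely many homeomorphism types. Each of them carries only finitely many smooth structures up to diffeomorphism \cite{KS}.

For $n=4$, Proposition~\ref{prop:contract} gives a common contractibility function. A precompact class of closed $n$-manifolds, $n\neq3$, with a common contractibility function contains finitely many homeomorphism types \cite{GPW,Ferry}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sphere}]
If an open cone over a compact space is an $n$-manifold, then it is an increasing union of dilates of a Euclidean neighbourhood of the vertex. It is therefore homeomorphic to $\R^n$, by Brown's theorem \cite{Brown}.

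(a) A tangent cone of $X$ is a metric cone \cite{CC97}. By a diagonal argument, it is itself a limit as in Theorem~\ref{thm:main}. So it is a manifold, and the observation above applies.

(b) Suppose there are counterexamples $M_i$ with $\diam M_i\to\pi$. By \cite{CC96}, a subsequence converges to a spherical suspension $X$. Theorem~\ref{thm:main}, applied after a fixed rescaling, shows that $X$ is a manifold homeomorphic to $M_i$ for large $i$. The complement of a pole in $X$ is an open cone, hence homeomorphic to $\R^n$. So $X$ is homeomorphic to $\mathbb{S}^n$, which is a contradiction.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Anderson} M. T. Anderson, \emph{Short geodesics and gravitational instantons}, J. Differential Geom. 31 (1990).

\bibitem{AndersonDiam} M. T. Anderson, \emph{Metrics of positive Ricci curvature with large diameter}, Manuscripta Math. 68 (1990).

\bibitem{BCW} R. Bamler, E. Cabezas-Rivas, B. Wilking, \emph{The Ricci flow under almost non-negative curvature conditions}, Invent. Math. 217 (2019).

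\bibitem{Brown} M. Brown, \emph{The monotone union of open $n$-cells is an open $n$-cell}, Proc. Amer. Math. Soc. 12 (1961).

\bibitem{BPS} E. Bru\`e, A. Pigati, D. Semola, \emph{Topological regularity and stability of noncollapsed spaces with Ricci curvature bounded below}, arXiv:2405.03839.

\bibitem{Cannon} J. W. Cannon, \emph{Shrinking cell-like decompositions of manifolds. Codimension three}, Ann. of Math. 110 (1979).

\bibitem{Chahine} Y. K. Chahine, \emph{Volume estimates for tubes around submanifolds using integral curvature bounds}, J. Geom. Anal. 30 (2020).

\bibitem{CF} T. A. Chapman, S. Ferry, \emph{Approximating homotopy equivalences by homeomorphisms}, Amer. J. Math. 101 (1979).

\bibitem{CC96} J. Cheeger, T. H. Colding, \emph{Lower bounds on Ricci curvature and the almost rigidity of warped products}, Ann. of Math. 144 (1996).

\bibitem{CC97} J. Cheeger, T. H. Colding, \emph{On the structure of spaces with Ricci curvature bounded below. I}, J. Differential Geom. 46 (1997).

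\bibitem{Colding} T. H. Colding, \emph{Ricci curvature and volume convergence}, Ann. of Math. 145 (1997).

\bibitem{Daverman} R. J. Daverman, \emph{Decompositions of manifolds}, Academic Press, 1986.

\bibitem{Edwards} R. D. Edwards, \emph{The topology of manifolds and cell-like maps}, Proceedings of the International Congress of Mathematicians (Helsinki, 1978).

\bibitem{Ferry} S. Ferry, \emph{Topological finiteness theorems for manifolds in Gromov-Hausdorff space}, Duke Math. J. 74 (1994).

\bibitem{GPW} K. Grove, P. Petersen, J.-Y. Wu, \emph{Geometric finiteness theorems via controlled topology}, Invent. Math. 99 (1990); erratum, Invent. Math. 104 (1991).

\bibitem{HL} F. R. Harvey, H. B. Lawson, \emph{Geometric plurisubharmonicity and convexity: an introduction}, Adv. Math. 230 (2012).

\bibitem{HK} E. Heintze, H. Karcher, \emph{A general comparison theorem with applications to volume estimates for submanifolds}, Ann. Sci. \'Ecole Norm. Sup. 11 (1978).

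\bibitem{Kapovitch} V. Kapovitch, \emph{Perelman's stability theorem}, Surveys in Differential Geometry XI, International Press, 2007.

\bibitem{KS} R. C. Kirby, L. C. Siebenmann, \emph{Foundational essays on topological manifolds, smoothings, and triangulations}, Ann. of Math. Studies 88, 1977.

\bibitem{Lai} Y. Lai, \emph{Ricci flow under local almost non-negative curvature conditions}, Adv. Math. 343 (2019).

\bibitem{Lee} M.-C. Lee, \emph{Ricci flow under Kato-type curvature lower bound}, arXiv preprint, 2023.

\bibitem{LN} A. Lytchak, K. Nagano, \emph{Topological regularity of spaces with an upper curvature bound}, J. Eur. Math. Soc. 24 (2022).

\bibitem{MT} A. D. McLeod, P. M. Topping, \emph{Pyramid Ricci flow in higher dimensions}, Math. Z. 296 (2020).

\bibitem{Otsu} Y. Otsu, \emph{On manifolds of positive Ricci curvature with large diameter}, Math. Z. 206 (1991).

\bibitem{Perelman} G. Perelman, \emph{Construction of manifolds of positive Ricci curvature with big volume and large Betti numbers}, Comparison Geometry, MSRI Publ. 30, 1997.

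\bibitem{Petersen} P. Petersen, \emph{A finiteness theorem for metric spaces}, J. Differential Geom. 31 (1990).

\bibitem{Quinn83} F. Quinn, \emph{Resolutions of homology manifolds, and the topological characterization of manifolds}, Invent. Math. 72 (1983).

\bibitem{Quinn87} F. Quinn, \emph{An obstruction to the resolution of homology manifolds}, Michigan Math. J. 34 (1987).

\bibitem{RZ} P. Reiser, M. Zarei, \emph{Local topology of Riemannian manifolds with lower intermediate Ricci curvature bounds}, arXiv:2609.10268.

\bibitem{Sha} J.-P. Sha, \emph{$p$-convex Riemannian manifolds}, Invent. Math. 83 (1986).

\bibitem{Shen} Z. Shen, \emph{On complete manifolds of nonnegative $k$th-Ricci curvature}, Trans. Amer. Math. Soc. 338 (1993).

\bibitem{Simon} M. Simon, \emph{Ricci flow of non-collapsed three manifolds whose Ricci curvature is bounded from below}, J. Reine Angew. Math. 662 (2012).

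\bibitem{ST} M. Simon, P. M. Topping, \emph{Local mollification of Riemannian metrics using Ricci flow, and Ricci limit spaces}, Geom. Topol. 25 (2021).

\bibitem{White} B. White, \emph{The maximum principle for minimal varieties of arbitrary codimension}, Comm. Anal. Geom. 18 (2010).

\bibitem{Wu} H. Wu, \emph{Manifolds of partially positive curvature}, Indiana Univ. Math. J. 36 (1987).

\bibitem{Zhu} S.-H. Zhu, \emph{A finiteness theorem for Ricci curvature in dimension three}, J. Differential Geom. 37 (1993).

\end{thebibliography}

\end{document}
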